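\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\boldsymbol{\zeta}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Khintchine's theorem on Bedford--McMullen carpets and sponges}
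\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Khintchine's theorem on simultaneous approximation for Bernoulli measures on irreducible Bedford--McMullen carpets and sponges, with no restriction on their dimension. This answers a question of Kleinbock, Lindenstrauss and Weiss for a class of non-conformal fractal measures. We deduce it from the exponentially fast equidistribution of expanding translates of these measures in the space of lattices. The proof uses the product structure of the measures inside approximate cubes, together with elementary entropy inequalities.
\end{abstract}

\maketitle

\section{Introduction and main results}

Dynamics on the space of lattices has recently led to a precise description of how well typical points of a self-similar fractal can be approximated by rationals. The relevant flow magnifies all directions of $\R^d$ at the same rate. A self-similar measure reproduces itself under this magnification, so the flow can be modelled by a random walk. A self-affine measure reproduces itself only when different directions are magnified at different rates, and the random walk model is lost. In this paper we show that, for the self-affine measures of Bedford and McMullen, enough independence survives in the magnifications to recover the same description.

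Throughout, $d\geq2$ and $|\cdot|$ is the maximum norm. The letters $c$ and $C$ denote positive constants whose values may change.

\subsection{Rational approximation on fractals}
Given a non-increasing function $\psi:\N\to(0,\infty)$, let $W(\psi)$ be the set of $x\in\R^d$ such that $|qx-p|<\psi(q)$ for infinitely many $(p,q)\in\Z^d\times\N$. We say that a probability measure $\mu$ on $\R^d$ satisfies the \emph{Khintchine dichotomy} if, for every such $\psi$,
\begin{equation}\label{eq:dich}
\mu(W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)^d<\infty,\\ 1&\text{if }\sum_q\psi(q)^d=\infty.\end{cases}
\end{equation}
Khintchine proved this for Lebesgue measure on the unit cube. Mahler \cite{Ma} asked how well points of the middle-third Cantor set can be approximated, and Kleinbock, Lindenstrauss and Weiss \cite{KLW} raised the following more general problem.

\begin{question}\label{q}
Which fractal measures satisfy an analogue of Khintchine's theorem?
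\end{question}

The first results showed that very well approximable points are null \cite{We,KLW,PV}, and later that badly approximable points are null \cite{EFS,SW}. The full dichotomy was proved by Khalil and Luethi \cite{KL} for rational self-similar measures of large dimension. Fourier methods apply to missing-digit measures, and products of them, when the bases are large and few digits are missing; see for example \cite{CY}. The self-similar case was then settled by B\'enard, He and Zhang.

\begin{thm}[\cite{BHZ1,BHZ2}]\label{thm:bhz}
A self-similar measure on $\R$ or $\R^d$ which gives no mass to proper affine subspaces satisfies the Khintchine dichotomy.
\end{thm}

Much less is known in the self-affine case. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} studied the dimension of the set of badly approximable points on self-affine sponges. Prohaska, Sert and Shi \cite{PSS} showed that typical points of such sponges are not badly approximable in a \emph{weighted} sense. Their weights are chosen to match the contraction ratios, which restores the random walk. We consider the classical, unweighted problem.

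\subsection{Equidistribution of self-affine sponges}
Fix integers $2\leq m_1<\dots<m_d$ and a set of digits
\[
\cD\subset\prod_{i=1}^d\{0,\dots,m_i-1\}.
\]
Let $\omega_k=(\omega_{k,1},\dots,\omega_{k,d})$, $k\geq1$, be independent and identically distributed, with support $\cD$. The law $\mu$ of the point
\[
x=\sum_{k\geq1}\big(\omega_{k,1}m_1^{-k},\dots,\omega_{k,d}m_d^{-k}\big)
\]
is a \emph{Bernoulli measure on a Bedford--McMullen sponge} \cite{Be,Mc,KP}. When $d=2$ its support is called a \emph{carpet}.

\begin{defn}\label{def:irr}
The measure $\mu$ is \emph{irreducible} if, for each $1\leq i\leq d$, there are two elements of $\cD$ which agree in the first $i-1$ coordinates and differ in the $i$th.
\end{defn}

This condition also appears in \cite{DFSU}. For a carpet it says that at least two columns are occupied and that some column contains two rectangles. It allows measures of arbitrarily small dimension, and by the dimension formula in \cite{KP} it holds automatically when $\dim\mu>d-1$.

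Let $G=\SL_{d+1}(\R)$, and let $X=G/\SL_{d+1}(\Z)$ be the space of unimodular lattices, with invariant probability measure $m_X$. Put
\[
a_t=\begin{pmatrix}e^{t/(d+1)}I_d&0\\0&e^{-dt/(d+1)}\end{pmatrix},\qquad
u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix},\qquad z_t(x)=a_tu(x)\Z^{d+1}.
\]
For a smooth function $f:X\to\R$, let $\|f\|_{\infty,\ell}$ be the largest supremum norm of a derivative of $f$ of order at most $\ell$, taken along a fixed basis of the Lie algebra of $G$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\mu$ be an irreducible Bernoulli measure on a Bedford--McMullen sponge. There are $\ell\in\N$ and $c,C>0$ such that, for all $T\geq0$ and all smooth $f$,
\begin{equation}\label{eq:single}
\Big|\int f(z_T)\,d\mu-\int f\,dm_X\Big|\leq Ce^{-cT}\|f\|_{\infty,\ell}.
\end{equation}
Moreover, for each $\theta\in(0,1)$ there are $c_\theta,C_\theta>0$ such that, for $0\leq T'\leq\theta T$ and smooth $f_1,f$,
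\begin{equation}\label{eq:double}
\Big|\int f_1(z_{T'})f(z_T)\,d\mu-\int f_1(z_{T'})\,d\mu\int f\,dm_X\Big|\leq C_\theta e^{-c_\theta T}\|f_1\|_{\infty,1}\|f\|_{\infty,\ell}.
\end{equation}
\end{thm}

The proof first shows that the translated measure has nearly full dimension at a small scale, and then applies mixing. This strategy is familiar from \cite{BFLM,LM,BH}, and our use of mixing is as in \cite{BHZ1}. In \cite{BH,BHZ1,BHZ2} the growth of dimension comes from multislicing estimates, which rest on discretised projection theorems of Bourgain type. Here we split the digits into two independent families. One family supplies directions of projection, and the other is kept as an additive noise. If the dimension fails to grow, then the projections have small doubling, and the noise forces them to have nearly full dimension. No sum-product theorem is needed.

\subsection{Khintchine's theorem}
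Theorem \ref{thm:main} answers Question \ref{q} for irreducible sponges.

\begin{thm}\label{thm:khin}
Every irreducible Bernoulli measure on a Bedford--McMullen sponge satisfies the Khintchine dichotomy \eqref{eq:dich}.
\end{thm}

In particular, this applies to every Bernoulli measure of dimension greater than $1$ on a planar carpet. Taking $\cD$ to be a product gives another case which is not covered by Theorem \ref{thm:bhz}.

\begin{cor}
Let $m_1,\dots,m_d\geq2$ be distinct integers. Let $\mu_i$ be the natural measure on a set of numbers whose base $m_i$ digits are restricted to a set with at least two elements. Then $\mu_1\times\dots\times\mu_d$ satisfies the Khintchine dichotomy.
\end{cor}

Some non-degeneracy is necessary in Theorem \ref{thm:khin}, since a sponge can lie in a rational hyperplane. We do not treat sponges which span $\R^d$ but are not irreducible; see Section \ref{sec:prospects}.

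\section{Lattices and entropy}

\subsection{The space of lattices}
Let $\fg$ be the Lie algebra of $G$ and write $D=\dim G=d(d+2)$. We have
\[
\fg=\fu\oplus\fg_0\oplus\fu^-,
\]
where $\Ad(a_t)$ acts on the three summands by $e^t$, $1$ and $e^{-t}$. We identify $\fu$ with $\R^d$, so that $\exp(x)=u(x)$ and $a_tu(x)=u(e^tx)a_t$.

Give $X$ the metric induced by a right-invariant Riemannian metric on $G$. The action of $g\in G$ on $X$ is $C\|\Ad(g)\|$-Lipschitz. Let $\sys(z)\leq1$ be the length of a shortest non-zero vector of $z\in X$, and put $\Delta(z)=-\log\sys(z)$. We use the standard bound on the injectivity radius: there is $C_0\geq1$ such that
\begin{equation}\label{eq:inj}
Y\mapsto\exp(Y)z\quad\text{is a $C_0$-bi-Lipschitz chart on }\{|Y|\leq C_0^{-1}e^{-C_0\Delta(z)}\}.
\end{equation}
Define $\|f\|_{2,\ell}$ in the same way as $\|f\|_{\infty,\ell}$, using the norm of $L^2(m_X)$. We need two facts from Kleinbock and Margulis.

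\begin{prop}[Sections 3 and 7 of \cite{KM}]\label{prop:km}
\leavevmode
\begin{enumerate}
\item There are $\ell\geq1$ and $\kappa,C>0$ such that, for $g\in G$ and smooth $f_1,f_2$,
\[
\Big|\int (f_1\circ g)f_2\,dm_X-\int f_1\,dm_X\int f_2\,dm_X\Big|\leq C\|g\|^{-\kappa}\|f_1\|_{2,\ell}\|f_2\|_{2,\ell}.
\]
\item For $0<\rho\leq1$ we have $m_X\{\sys\leq\rho\}\asymp\rho^{d+1}$.
\end{enumerate}
\end{prop}

We fix this $\ell$ for the rest of the paper.

\subsection{Entropy inequalities}
All random variables in this subsection take finitely many values. We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. We use their standard properties \cite{CT}, including Han's inequality
\[
\sum_{i=1}^nH\big((Y_j)_{j\neq i}\big)\geq(n-1)H(Y_1,\dots,Y_n).
\]
For probability distributions $p,q$ and an event $E$, we have
\begin{align}
H(q)&\geq-\log\max_y p(y)-\KL(q\|p),\label{eq:kl1}\\
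q(E)\log(1/p(E))&\leq\KL(q\|p)+\log2.\label{eq:kl2}
\end{align}
If $(A,B)$ has law $q$ and $p=p_1\times p_2$ is a product, then
\begin{equation}\label{eq:kl3}
I(A;B)\leq\E\,\KL\big(\operatorname{law}(A\mid B)\,\|\,p_1\big)\leq\KL(q\|p).
\end{equation}
For independent copies $A_1,\dots,A_r$ of a variable in an abelian group, the Kaimanovich--Vershik inequality \cite{KV} gives
\begin{equation}\label{eq:kv}
H(A_1+\dots+A_r)\leq H(A_1)+(r-1)\big(H(A_1+A_2)-H(A_1)\big).
\end{equation}
Combining \eqref{eq:kv} with the flattening of repeated convolutions is an idea that we take from Hochman \cite{Ho}.

Finally, we need the entropic Balog--Szemer\'edi--Gowers lemma of Tao \cite{Ta}. We include the short argument from \cite{GGMT}.

\begin{lemma}\label{lem:bsg}
Let $A,B$ take values in an abelian group and put $U=A+B$. If $A',A''$ are conditionally independent copies of $A$ given $U$, then
\[
H(A'+A''\mid U)\leq H(U)+2I(A;B).
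\]
\end{lemma}

\begin{proof}
Put $B'=U-A'$, $B''=U-A''$ and $V=A'+A''-U$, so that $V=A'-B''=A''-B'$. By submodularity,
\begin{align*}
H(V)+H(V,A',B')&\leq H(V,A')+H(V,B')\\
&=H(A',B'')+H(A'',B')\leq2H(A)+2H(B).
\end{align*}
Also $H(V,A',B')=H(A',A'',U)=2H(A,B)-H(U)$. Hence $H(V)\leq H(U)+2I(A;B)$. The lemma follows because $H(A'+A''\mid U)\leq H(V)$.
\end{proof}

\section{Magnifying the sponge}

From now on $\mu$ is irreducible, and constants may depend on $\mu$.

\subsection{Approximate cubes and product structure}
We say that the digit $\omega_{k,i}$ has \emph{level} $k$ and \emph{scale} $k\log m_i$. Let $\cF_S$ be the $\sigma$-algebra generated by the digits of scale at most $S$. Its atoms correspond to the usual approximate cubes, whose sides are comparable to $e^{-S}$. With $e_1,\dots,e_d$ the standard basis, write
\[
x(a,b)=\sum_{(k,i)\,:\,a<k\log m_i\leq b}\omega_{k,i}m_i^{-k}e_i=x^0(a,b)+x^1(a,b),
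\]
where $x^0$ collects the terms of even level and $x^1$ those of odd level. Each of these vectors has length $O(e^{-a})$.

Ferguson, Fraser and Sahlsten \cite{FFS} showed that the magnifications of a Bernoulli measure on a carpet are asymptotically products of a projection and a fibre measure. We need the following finite-scale form of this product structure. Fix $\lambda$ with
\[
1<\lambda<\min_{i<d}\frac{\log m_{i+1}}{\log m_i}.
\]

\begin{lemma}\label{lem:prod}
Conditionally on $\cF_S$, the digits of scale in $(S,\lambda S]$ are independent. If $\omega_{k,i}$ is such a digit, then its prefix $(\omega_{k,1},\dots,\omega_{k,i-1})$ is $\cF_S$-measurable, and the law of $\omega_{k,i}$ given $\cF_S$ is its law given this prefix.
\end{lemma}

\begin{proof}
If $S<k\log m_i\leq\lambda S$, then $k\log m_j<S$ for $j<i$ and $k\log m_j>\lambda S$ for $j>i$. Thus each level has at most one digit in the given range of scales, and at such a level $\cF_S$ reveals exactly the prefix. Different levels are independent.
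\end{proof}

\subsection{Flattening of convolutions}
A \emph{$\delta$-slab} is the $\delta$-neighbourhood of an affine hyperplane.

\begin{lemma}\label{lem:flat}
There is $\sigma>0$, and for each $\eta\in(0,1)$ there are $r\in\N$ and $c,C>0$, with the following property. Let $S\leq a<b\leq\lambda S$, and let $\nu$ be the law of $x^0(a,b)$, or of $x^1(a,b)$, given $\cF_S$. Outside a set of atoms of total probability at most $Ce^{-c(b-a)}$, we have
\begin{align}
\nu^{*r}(B)&\leq Ce^{-(d-\eta)(b-a)}&&\text{for every ball $B$ of radius $e^{-b}$},\label{eq:flat}\\
\nu(N)&\leq Ce^{-\sigma(b-a)}&&\text{for every $e^{-b}$-slab $N$}.\label{eq:slab}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:prod} the coordinates are independent under $\nu$, so we first consider one coordinate $i$. Put $m=m_i$. The relevant levels form an interval of $n=(b-a)/\log m+O(1)$ integers.

By irreducibility there is a prefix of positive probability, given which the $i$th digit has a law $\nu_i$ that is not a point mass. Call a level \emph{active} if it has this prefix and the required parity. Divide the levels into $\lfloor n/g^2\rfloor$ consecutive blocks of length $g^2$ and a remainder. Call a block \emph{good} if one of its last $g$ levels is active. Choose $g\geq3$ so large that $(g+2)/g^2\leq\eta/2d$ and each block is good with probability at least $1-\eta/4d$. By Hoeffding's inequality, outside an $\cF_S$-measurable event of probability at most $Ce^{-cn}$, the number $J$ of good blocks satisfies
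\[
J\geq(1-\eta/2d)\lfloor n/g^2\rfloor.
\]
Select one active level among the last $g$ levels of each good block. This gives levels $k_1>\dots>k_J$ whose gaps are at least $g^2-g$.

Put $M=m^{g^2-g}$. The differences of points in the support of $\nu_i$ generate $h\Z$ for some $1\leq h<m$. Up to translation, $\nu_i^{*r}$ therefore converges modulo $M$ to the uniform measure on a subgroup with at least $M/m$ elements. Fix $r$ so large that, for every $i$, the measure $\nu_i^{*r}$ gives mass at most $2m/M$ to each residue class.

Under $\nu^{*r}$, the $i$th coordinate is $\sum_kB_km^{-k}$, where the $B_k$ are independent and each $B_{k_j}$ has law $\nu_i^{*r}$. Condition on the $B_k$ at levels which were not selected. A prescribed value of the sum determines $B_{k_1}$ modulo $M$. Once $B_{k_1}$ is revealed it determines $B_{k_2}$ modulo $M$, and so on. Each value therefore has probability at most
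\[
(2m/M)^J\leq m^{-(g^2-g-2)J}\leq Ce^{-(1-\eta/d)(b-a)}.
\]
Distinct values are at least $e^{-b}$ apart. Multiplying over the coordinates gives \eqref{eq:flat}.

Let $r_0$ be the integer corresponding to $\eta=1/2$. A sum of $r_0$ points of $N\cap\operatorname{supp}\nu$ lies in a fixed $r_0e^{-b}$-slab and has length $O(e^{-a})$. This region is covered by $Ce^{(d-1)(b-a)}$ balls of radius $e^{-b}$. Hence $\nu(N)^{r_0}\leq Ce^{-(b-a)/2}$, which is \eqref{eq:slab} with $\sigma=1/(2r_0)$.
\end{proof}

\subsection{Excursions into the cusp}
The next estimate uses the simplex lemma, as in Pollington and Velani \cite{PV}.

\begin{lemma}\label{lem:cusp}
For every $\gamma>0$ there are $c,C>0$ such that
\[
\mu\Big\{x:\max_{0\leq t\leq T}\Delta(z_t(x))>\gamma T\Big\}\leq Ce^{-cT}.
\]
\end{lemma}

\begin{proof}
For $x$ in this set there are $t\in[0,T]$ and a non-zero $(p,q)\in\Z^d\times\Z$ such that
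\[
|qx-p|<e^{-t/(d+1)-\gamma T},\qquad 0\leq q<e^{dt/(d+1)}.
\]
Then $q\neq0$. Let $j\in[0,T]$ be the integer with $e^j\leq q<e^{j+1}$, and put $R=(1+1/d)j$. We obtain $|x-p/q|<e^{-R-\gamma T}$. It suffices to bound the probability of such an approximation for each $j$.

Put $S=R+\gamma T/2$ and $b=S+\min\{1,\lambda-1\}\gamma T/2$, so that $b\leq\lambda S$ and $b\leq R+\gamma T$. Given $\cF_S$, the points $p/q$ which can occur lie in a cube of volume $O(e^{-(d+1)j-d\gamma T/2})$. A non-degenerate simplex with such vertices has volume at least $e^{-(d+1)(j+1)}/d!$. For large $T$ these points therefore lie on one hyperplane, and $x$ lies in an $e^{-b}$-slab determined by $\cF_S$.

Now $x=x(0,S)+x^0(S,b)+x^1(S,b)+O(e^{-b})$. Conditioning also on $x^1(S,b)$ and using Lemmas \ref{lem:prod} and \ref{lem:flat}, we see that the probability is at most $Ce^{-c(b-S)}$. Since $b-S$ is a fixed positive multiple of $T$, summing over $j$ proves the lemma.
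\end{proof}

\section{Proof of the main result}

It is enough to prove \eqref{eq:double}, since \eqref{eq:single} is the case $f_1=1$. The argument has four steps.
\begin{itemize}
\item[(1)] If exponential equidistribution fails, then it fails on approximate cubes whose remaining digits satisfy the estimates of the previous section.
\item[(2)] By mixing, this failure produces an event of subexponentially small probability on which the translated measure has deficient entropy. Proposition \ref{prop:key} says that no such event exists.
\item[(3)] In local coordinates, entropy at a later time is controlled by the entropy of certain projections of $\fg$. We prove that these projections carry more than their proportional share, unless the entropy is already nearly maximal.
\item[(4)] This gives a linear recurrence inequality in time and scale, and iterating it proves Proposition \ref{prop:key}.
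\end{itemize}

\subsection{Reduction to independent digits}\label{sec:red}
Suppose that \eqref{eq:double} fails for some $\theta$ and every choice of $c_\theta,C_\theta$. Then along a sequence $T\to\infty$ there are $T'\leq\theta T$ and functions with $\|f_1\|_{\infty,1}\leq1$, $\|f\|_{\infty,\ell}\leq1$ and $\int f\,dm_X=0$, such that
\begin{equation}\label{eq:fail}
\Big|\int f_1(z_{T'})f(z_T)\,d\mu\Big|\geq e^{-o(T)}.
\end{equation}
Choose $\theta'\in(\theta,1)$ with $2-\theta'\leq\lambda\theta'$. Put $S=\theta'T$ and $L=T-S$, so that $S+2L\leq\lambda S$. All limits in this section are taken along the sequence, and we suppress dependence on $L$ from the notation.

Set $z=z_S(x(0,S))$, and for $0\leq a\leq b\leq2$ put
\[
v(a,b)=e^Sx^0(S+aL,S+bL),\qquad w(a,b)=e^Sx^1(S+aL,S+bL).
\]
These vectors have length $O(e^{-aL})$. For $0\leq t\leq1$ define
\[
Z_t=a_{tL}\,u\big(v(0,t)+w(0,2)\big)z.
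\]
Thus the even digits enter $Z_t$ only when the flow has magnified them to unit size, while the odd digits are always present.

\begin{lemma}\label{lem:red}
There are $\eps=e^{-o(L)}$ and atoms of $\cF_S$ whose conditional probabilities $P$ have the following properties.
\begin{enumerate}
\item $|\E_Pf(a_Lu(v(0,2)+w(0,2))z)|\geq\eps$.
\item With $P$-probability at least $1-\eps/4$, we have $\sup_t\Delta(Z_t)\leq o(L)$.
\item For each rational $\eta\in(0,1)$ and all rational $0\leq a<b\leq2$, the following holds for large $L$. If $\nu$ is the $P$-law of $v(a,b)$ or $w(a,b)$, then
\[
\nu^{*r}(B)\leq Ce^{-(d-\eta)(b-a)L},\qquad \nu(N)\leq Ce^{-\sigma(b-a)L}
\]
for all balls $B$ of radius $e^{-bL}$ and all $e^{-bL}$-slabs $N$. Here $r$, $C$ and $\sigma$ are as in Lemma \ref{lem:flat}.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f_1(z_{T'})$ is within $O(e^{T'-S})$ of an $\cF_S$-measurable function, and $z_T(x)$ is within $O(e^{-L})$ of the lattice in (1). By \eqref{eq:fail}, the average over atoms of the left side of (1) is therefore at least $2\eps$, for some $\eps=e^{-o(L)}$. Since $|f|\leq1$, property (1) holds on atoms of total probability at least $\eps$.

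Each fixed instance of (3) fails on a set of exponentially small probability, by Lemma \ref{lem:flat}. Next, $Z_t$ differs from $z_{S+tL}(x)$ by a bounded element of $G$. For fixed $\gamma>0$, Lemma \ref{lem:cusp} and Markov's inequality show that the atoms with
\[
P\Big(\sup_t\Delta(Z_t)>\gamma L\Big)>\eps/4
\]
also have exponentially small total probability. Consequently, for large $L$, we can satisfy (1) together with any fixed finite list of these conditions. Let the list grow, and let $\gamma$ tend to zero, sufficiently slowly.
\end{proof}

We fix these atoms. Under $P$ the lattice $z$ is constant, and the digits occurring in $v$ and $w$ are independent.

\subsection{From entropy to equidistribution}
For $s>0$ put $\delta_s=e^{-sL}$. Choose a maximal $\delta_s$-separated subset of $X$, and let $[y]_s$ be a point of this set nearest to $y\in X$. For a vector $Y$ in $\R^d$ or $\fg$, let $[Y]_s$ be obtained by rounding its coordinates to $\delta_s\Z$.

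We repeatedly use the following observation. If one random variable determines a point or vector $Y$ to within $R\delta_s$, where $1\leq R\leq e^{o(L)}$, then the conditional entropy of $[Y]_s$ is $O(1+\log R)$. By \eqref{eq:inj} and a comparison of volumes, we also have
\begin{equation}\label{eq:max}
H([Z]_s)\leq DsL+o(L)\qquad\text{whenever }\Delta(Z)\leq o(L).
\end{equation}

\begin{prop}\label{prop:key}
For every $\eta\in(0,1)$ there is $c_\eta>0$, depending only on $\eta$ and $\mu$, with the following property. Let $Q$ be obtained by conditioning $P$ on an event of probability $e^{-o(L)}$ on which $\sup_t\Delta(Z_t)\leq o(L)$. If $\tau_0<c_\eta/3$ is the reciprocal of a positive integer, then
\[
H_Q([Z_{1-\tau_0}]_{2\tau_0})\geq2\tau_0(D-\eta)L-o(L).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:key}]
Put $\kappa_1=\min\{\sigma,\kappa\}/2$. Choose $\eta<\kappa_1/2$, then $\tau_0$ as in the proposition, and write $t_0=1-\tau_0$. Let $\zeta=e^{t_0L}v(t_0,2)$ and define
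\[
F(y)=\E_Pf(a_{\tau_0L}u(\zeta)y),\qquad y\in X.
\]
This function is $Ce^{\tau_0L}$-Lipschitz. If $\zeta'$ is an independent copy of $\zeta$, then invariance of $m_X$ and Proposition \ref{prop:km}(1) give
\begin{align*}
\int F^2\,dm_X&=\E\int f\big(u(e^{\tau_0L}(\zeta-\zeta'))y\big)f(y)\,dm_X(y)\\
&\leq C\,\E\big(1+e^{\tau_0L}|\zeta-\zeta'|\big)^{-\kappa}.
\end{align*}
Applying Lemma \ref{lem:red}(3) to the independent summand $v(t_0,t_0+\tau_0/2)$ shows that $|\zeta-\zeta'|\leq e^{-\tau_0L/2}$ with probability at most $Ce^{-\sigma\tau_0L/2}$. Thus
\begin{equation}\label{eq:L2}
\int F^2\,dm_X\leq Ce^{-\kappa_1\tau_0L}.
\end{equation}

Since $\zeta$ is independent of $Z_{t_0}$, Lemma \ref{lem:red}(1) says that $|\E_PF(Z_{t_0})|\geq\eps$. Hence the event
\[
|F(Z_{t_0})|\geq\eps/2,\qquad \sup_t\Delta(Z_t)\leq o(L)
\]
has probability at least $\eps/4$. Let $Q$ be $P$ conditioned on this event.

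Consider the balls of radius $\delta_{2\tau_0}/3$ around the values taken by $[Z_{t_0}]_{2\tau_0}$ under $Q$. They are disjoint, and each has measure comparable to $e^{-2\tau_0DL}$ by \eqref{eq:inj}. For large $L$, the Lipschitz bound gives $|F|\geq\eps/4$ on all of them. By \eqref{eq:L2} their number is at most $C\eps^{-2}e^{(2D-\kappa_1)\tau_0L}$. Therefore
\[
H_Q([Z_{t_0}]_{2\tau_0})\leq2\tau_0(D-\kappa_1/2)L+o(L),
\]
which contradicts Proposition \ref{prop:key}.
\end{proof}

It remains to prove Proposition \ref{prop:key}.

\subsection{Projections of the Lie algebra}
For $\zeta\in\R^d$ and $Y\in\fg$, let $\pi_\zeta Y$ and $\rho_\zeta Y$ be the components of $\Ad(u(\zeta))Y$ in $\fu$ and in $\fu\oplus\fg_0$, respectively. Write $\hat\zeta$ for the column vector $(-\zeta,1)$. Matrix multiplication gives
\[
\pi_\zeta Y=(I_d\ \ \zeta)\,Y\hat\zeta,\qquad
\ker\rho_\zeta=\{\hat\zeta\phi:\phi\text{ a row vector with }\phi\hat\zeta=0\}.
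\]
In particular $\pi_\zeta$ is the identity on $\fu$. For bounded $\zeta$, the length $|\pi_\zeta Y|$ is comparable to the distance from $Y\hat\zeta$ to the line $\R\hat\zeta$.

Call a tuple $\bz=(\zeta_1,\dots,\zeta_{d+3})$ \emph{spread} if its points are bounded and any $d+1$ of them span a simplex of volume at least $e^{-o(L)}$. Once the bounds in this definition are specified, all estimates below are uniform over spread tuples. Abbreviate $\pi_i=\pi_{\zeta_i}$ and $\rho_i=\rho_{\zeta_i}$.

\begin{lemma}\label{lem:frame}
Let $\bz$ be spread, and let $J$ consist of any $d+2$ of the indices.
\begin{enumerate}
\item The map $Y\mapsto(\pi_iY)_{i\in J}$ is an isomorphism $\fg\to(\R^d)^J$ whose inverse has norm at most $e^{o(L)}$.
\item We have $\fg=\bigoplus_{i\in J}\ker\rho_i$, and the associated projections have norm at most $e^{o(L)}$.
\item We have $\pi_{d+3}=\sum_{i=1}^{d+2}M_i\pi_i$ for invertible matrices $M_i$ with $\|M_i^{\pm1}\|\leq e^{o(L)}$.
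\end{enumerate}
\end{lemma}

\begin{proof}
By Cramer's rule there is a matrix $g$ with $\|g^{\pm1}\|\leq e^{o(L)}$ which takes the lines $\R\hat\zeta_i$, $i\in J$, to the coordinate axes of $\R^{d+1}$ and the line through $(1,\dots,1)$. After conjugating by $g$, it suffices to check (1) and (2) for this fixed configuration of lines.

A matrix preserving all these lines is scalar, and so vanishes if it has trace zero. Since $D=d(d+2)$, this proves (1). In (2), the kernels attached to the coordinate axes span the matrices with zero diagonal. The last kernel consists of matrices whose rows all equal the same vector with sum zero, and it supplies every diagonal of trace zero. Each kernel has dimension $d$, so the sum is direct.

The existence of the $M_i$ and the bound on their norms follow from (1). If $\pi_jY=0$ for all $j\leq d+2$ other than $i$, then $\pi_{d+3}Y=M_i\pi_iY$. Applying (1) with the index $i$ omitted gives $|\pi_iY|\leq e^{o(L)}|M_i\pi_iY|$. As $\pi_iY$ can be any vector, this proves (3).
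\end{proof}

\subsection{Entropy gain in local coordinates}\label{sec:gain}
Put $C_1=C_0+3$ and fix rational numbers satisfying
\begin{equation}\label{eq:range}
\tau>0,\qquad 0\leq t\leq1-\tau,\qquad C_1\tau\leq s\leq1.
\end{equation}
Write $Z=Z_t$. Let $W$ be the collection of digits occurring in $v(0,t)$ and $w(0,2)$, and let $P_W$ be its law under $P$.

In this subsection $\bz$ is a fixed spread tuple, and $W$ has an arbitrary law $Q'\ll P_W$ under which $\Delta(Z)\leq o(L)$. All entropies refer to this law, and
\[
K=\KL(Q'\|P_W).
\]
The error terms will be uniform in $Q'$, given the bound on $\Delta(Z)$.

We isolate the noise between the scales $\delta_s$ and $\delta_{s+\tau}$ by putting
\[
w^\circ=e^{tL}w(t+s,t+s+\tau),\qquad Z^\circ=u(-w^\circ)Z.
\]
Then $|w^\circ|=O(\delta_s)$, and $w^\circ$ and $Z^\circ$ are independent under $P$. Define
\[
y=[Z^\circ]_{s-\tau},\qquad \hat y=(y,[Z^\circ]_s).
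\]
Both are functions of $Z^\circ$. By \eqref{eq:inj} we can write $Z=\exp(Y)y$ and $Z^\circ=\exp(Y^\circ)y$ with $|Y|,|Y^\circ|=O(\delta_{s-\tau})$, and then $\exp(Y)=\exp(w^\circ)\exp(Y^\circ)$. The Baker--Campbell--Hausdorff formula gives $Y=Y^\circ+w^\circ+O(\delta_s\delta_{s-\tau})$. Since $s\geq2\tau$, it follows that
\begin{equation}\label{eq:noise}
\pi_iY=\pi_iY^\circ+w^\circ+O(\delta_{s+\tau}).
\end{equation}

Write $H_j=H([Z]_{s+j\tau})$ for $j=-1,0,1$. As $Z$ and $Z^\circ$ are $O(\delta_s)$ apart, the following hold up to errors $O(1)$:
\begin{equation}\label{eq:inc}
H(y)=H_{-1},\qquad H([Y]_s\mid y)=H_0-H_{-1},\qquad H([Y]_{s+\tau}\mid\hat y)=H_1-H_0.
\end{equation}
Finally, put
\[
A_i=[\pi_iY]_{s+\tau},\qquad \beta=\frac1{d+3}\sum_{i=1}^{d+3}H(A_i\mid\hat y),\qquad H_*=H_1-H_0.
\]
Lemma \ref{lem:frame}(1) gives $\beta\geq H_*/(d+2)-o(L)$. The next lemma improves this bound and is the main step of the proof.

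\begin{lemma}\label{lem:gain}
For every $\eta\in(0,1)$ there are $c_\eta\in(0,\frac1{d+2}]$ and $C>0$, depending only on $\eta$ and $\mu$, such that
\[
\beta\geq\frac{H_*}{d+2}+c_\eta\big((D-\eta)\tau L-H_*\big)-CK-o(L).
\]
\end{lemma}

\begin{proof}
Let $\xi=(d+2)\beta-H_*$, so that $\xi\geq-o(L)$. In this proof, $O^*(\xi)$ denotes a quantity of absolute value at most $C\xi+o(L)$, with $C$ depending only on $\eta$ and $\mu$. Let $r$ be given by Lemma \ref{lem:flat} for a positive rational number less than $\eta/(d+2)$.

\emph{Step 1: the projections are nearly independent.} By Lemma \ref{lem:frame}(1) and \eqref{eq:inc}, any $d+2$ of the $A_i$ have joint entropy $H_*+o(L)$ given $\hat y$. The numbers
\[
\xi_j=\sum_{i\neq j}H(A_i\mid\hat y)-H_*
\]
are therefore at least $-o(L)$. Their average is $\xi$, so each is $O^*(\xi)$. Moreover $H(A_j\mid\hat y)-\beta=\xi-\xi_j$. Applying subadditivity to a set of indices and to its complement within a set of $d+2$ indices, we obtain
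\begin{equation}\label{eq:indep}
H\big((A_i)_{i\in J}\mid\hat y\big)=|J|\beta+O^*(\xi)\qquad\text{whenever }|J|\leq d+2.
\end{equation}

\emph{Step 2: small doubling.} Put
\[
\cC_0=(\hat y,A_3,\dots,A_{d+2}),\qquad A=A_1,\qquad B=[M_1^{-1}M_2A_2]_{s+\tau},\qquad U=A+B.
\]
By Lemma \ref{lem:frame}(3), the variables $B$ and $A_2$ determine each other up to $e^{o(L)}$ possibilities. Given $\cC_0$, the same is true of $U$ and $A_{d+3}$. It follows from \eqref{eq:indep} that each of $A$, $B$ and $U$ has entropy $\beta+O^*(\xi)$ given $\cC_0$, and that $H(A,B\mid\cC_0)=2\beta+O^*(\xi)$. In particular $I(A;B\mid\cC_0)=O^*(\xi)$.

Let $\cC=(\cC_0,U)$. Since $H(A\mid\cC)=H(A,B\mid\cC_0)-H(U\mid\cC_0)$, we have
\begin{equation}\label{eq:info}
H(A\mid\cC)=\beta+O^*(\xi),\qquad I(A;\cC\mid\hat y)=O^*(\xi).
\end{equation}
Let $A^{(1)},A^{(2)},\dots$ be conditionally independent copies of $A$ given $\cC$. Applying Lemma \ref{lem:bsg} for each value of $\cC_0$ and averaging gives
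\[
H(A^{(1)}+A^{(2)}\mid\cC)\leq\beta+O^*(\xi).
\]
Now apply \eqref{eq:kv} for each value of $\cC$. Together with \eqref{eq:info}, this yields
\begin{equation}\label{eq:upper}
H(A^{(1)}+\dots+A^{(r)}\mid\cC)\leq\beta+O^*(\xi).
\end{equation}

\emph{Step 3: the noise survives the conditioning.} Independently for each $j\leq r$, sample a pair $(Z_j^\circ,w_j^\circ)$ from the law of $(Z^\circ,w^\circ)$ given the value of $\hat y$ and the event $A=A^{(j)}$. The triples $(A^{(j)},Z_j^\circ,w_j^\circ)$ are then conditionally independent given $\cC$. Each $(\hat y,A^{(j)},Z_j^\circ,w_j^\circ)$ has the same law as $(\hat y,A,Z^\circ,w^\circ)$. In particular, $\hat y$ is a function of $Z_j^\circ$.

The pair $(Z_j^\circ,w_j^\circ)$ depends on $\cC$ only through $(\hat y,A^{(j)})$. By the chain rule, data processing and \eqref{eq:info},
\[
I(w_j^\circ;\cC\mid Z_j^\circ)\leq I(Z_j^\circ,w_j^\circ;\cC\mid\hat y)\leq I(A;\cC\mid\hat y)=O^*(\xi).
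\]
Let $\nu$ be the $P$-law of $w^\circ$. Since $w^\circ$ and $Z^\circ$ are independent under $P$, \eqref{eq:kl3} gives
\begin{align*}
\E\,\KL\big(\operatorname{law}(w_j^\circ\mid\cC,Z_j^\circ)\,\|\,\nu\big)
&=\E\,\KL\big(\operatorname{law}(w^\circ\mid Z^\circ)\,\|\,\nu\big)+I(w_j^\circ;\cC\mid Z_j^\circ)\\
&\leq K+O^*(\xi).
\end{align*}
The $w_j^\circ$ are independent given $\cC'=(\cC,Z_1^\circ,\dots,Z_r^\circ)$. Hence their joint conditional law has expected relative entropy at most $rK+O^*(\xi)$ with respect to $\nu^{\otimes r}$.

By Lemma \ref{lem:red}(3), the measure $\nu^{*r}$ gives mass at most $C\exp(-(d-\frac{\eta}{d+2})\tau L)$ to each ball of radius $\delta_{s+\tau}$. By \eqref{eq:noise}, the sum $\sum_jA^{(j)}$ and $\cC'$ together determine $\sum_jw_j^\circ$ to within $O(r\delta_{s+\tau})$. Using \eqref{eq:kl1} and data processing, we conclude that
\begin{align*}
H\Big(\sum_{j=1}^rA^{(j)}\,\Big|\,\cC\Big)&\geq H\Big(\Big[\sum_{j=1}^rw_j^\circ\Big]_{s+\tau}\,\Big|\,\cC'\Big)-O(1)\\
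&\geq\Big(d-\frac{\eta}{d+2}\Big)\tau L-rK-O^*(\xi).
\end{align*}
Compare this with \eqref{eq:upper} and multiply by $d+2$. For some $C'\geq1$ depending only on $\eta$ and $\mu$, we get
\[
(D-\eta)\tau L-H_*\leq C'\xi+(d+2)rK+o(L).
\]
Since $\beta=(H_*+\xi)/(d+2)$, the lemma holds with $c_\eta=1/((d+2)C')$.
\end{proof}

Define a probability vector by
\[
p_{-1}=\frac1{d+2},\qquad p_0=\frac d{d+2}+c_\eta,\qquad p_1=\frac1{d+2}-c_\eta,
\]
and write $g_i=a_{\tau L}u(\zeta_i)$.

\begin{lemma}\label{lem:local}
We have
\[
\frac1{d+3}\sum_{i=1}^{d+3}H([g_iZ]_s)\geq\sum_{j=-1}^1p_jH_j+c_\eta(D-\eta)\tau L-CK-o(L).
\]
\end{lemma}

\begin{proof}
The map $g_i^{-1}$ is $Ce^{\tau L}$-Lipschitz, so $[g_iZ]_s$ determines $y$ up to boundedly many possibilities. Next,
\[
g_iZ=\exp(\Ad(g_i)Y)\,g_iy,
\]
where $|\Ad(g_i)Y|=O(\delta_{s-2\tau})$ and $\Delta(g_iy)\leq\tau L+o(L)$. Since $s\geq(C_0+3)\tau$, the chart \eqref{eq:inj} applies at $g_iy$. Thus $[g_iZ]_s$ and $y$ determine $\Ad(g_i)Y$ to within $O(\delta_s)$. In particular they determine $\rho_iY$ to within $O(\delta_s)$ and $\pi_iY$ to within $O(\delta_{s+\tau})$.

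The variable $\hat y$ determines $y$, and determines $[\rho_iY]_s$ up to boundedly many possibilities. The chain rule therefore gives
\begin{equation}\label{eq:chain}
H([g_iZ]_s)\geq H(y)+H([\rho_iY]_s\mid y)+H(A_i\mid\hat y)-O(1).
\end{equation}

Let $J$ consist of $d+2$ indices, and decompose $Y=\sum_{j\in J}Y^{(j)}$ as in Lemma \ref{lem:frame}(2). For $i\in J$, the variable $[\rho_iY]_s$ determines each $Y^{(j)}$ with $j\neq i$ to within $e^{o(L)}\delta_s$. Han's inequality and \eqref{eq:inc} give
\[
\sum_{i\in J}H([\rho_iY]_s\mid y)\geq(d+1)(H_0-H_{-1})-o(L).
\]
Averaging over $J$, we see that the average over $i$ of the right side of \eqref{eq:chain} is at least
\[
H_{-1}+\frac{d+1}{d+2}(H_0-H_{-1})+\beta-o(L).
\]
Now apply Lemma \ref{lem:gain}.
\end{proof}

\subsection{Iteration}
Let $Q$ be as in Proposition \ref{prop:key}, so that $\KL(Q\|P)=o(L)$. Define
\[
h(t,s)=\liminf_{L\to\infty}\frac1LH_Q([Z_t]_s).
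\]
By \eqref{eq:max}, this lies in $[0,Ds]$.

\begin{lemma}\label{lem:rec}
For rational $t,s,\tau$ satisfying \eqref{eq:range},
\[
h(t+\tau,s)\geq\sum_{j=-1}^1p_jh(t,s+j\tau)+c_\eta(D-\eta)\tau.
\]
\end{lemma}

\begin{proof}
Let $W$ be as in Section \ref{sec:gain} and put $\zeta=e^{tL}v(t,t+\tau)$. Then $\zeta$ is bounded, it is independent of $W$ under $P$, and
\[
Z_{t+\tau}=a_{\tau L}u(\zeta)Z_t.
\]
Sample $W$ according to $Q$, and let $\zeta_1,\dots,\zeta_{d+3}$ be independent samples from the $Q$-law of $\zeta$ given $W$. Denote the joint law of $(W,\bz)$ by $\tilde Q$, and the $P$-law of $\zeta$ by $P_\zeta$. The chain rule gives
\begin{equation}\label{eq:joint}
\KL\big(\tilde Q\,\|\,P_W\times P_\zeta^{\otimes(d+3)}\big)\leq(d+3)\KL(Q\|P)=o(L).
\end{equation}

Fix a rational $\gamma\in(0,\tau]$. By Lemma \ref{lem:red}(3), applied to the independent summand $v(t,t+\gamma)$, every $e^{-\gamma L}$-slab has $P_\zeta$-measure at most $Ce^{-\sigma\gamma L}$. Consider the event that one of the $\zeta_i$ lies within $e^{-\gamma L}$ of the affine span of at most $d$ others. It has exponentially small probability under $P_\zeta^{\otimes(d+3)}$. By \eqref{eq:kl2} and \eqref{eq:joint}, it has $\tilde Q$-probability $o(1)$. Outside this event, any $d+1$ of the points span a simplex of volume at least $ce^{-d\gamma L}$. Letting $\gamma$ tend to zero slowly, we find that $\bz$ is spread with probability $1-o(1)$.

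For each spread value of $\bz$, apply Lemma \ref{lem:local} with $Q'$ the conditional law of $W$, and take expectations. By \eqref{eq:kl3} and \eqref{eq:joint}, the expectation of $K$ is $o(L)$. By \eqref{eq:max}, the values of $\bz$ which are not spread cause an error of only $o(L)$. Hence
\[
\frac1{d+3}\sum_iH([g_iZ_t]_s\mid\bz)\geq\sum_{j=-1}^1p_jH([Z_t]_{s+j\tau}\mid\bz)+c_\eta(D-\eta)\tau L-o(L).
\]
Each $g_iZ_t$ has the $Q$-law of $Z_{t+\tau}$, so the left side is at most $H_Q([Z_{t+\tau}]_s)$. On the right, removing the conditioning changes each entropy by at most $I(W;\bz)$, which is $o(L)$ by \eqref{eq:kl3}. Divide by $L$ and take lower limits, using $p_j\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $\varphi(t,s)=h(t,s)-(D-\eta)s$, so that $\varphi(t,s)\geq-Ds$. Since $p_1-p_{-1}=-c_\eta$, Lemma \ref{lem:rec} becomes
\begin{equation}\label{eq:super}
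\varphi(t+\tau,s)\geq\sum_{j=-1}^1p_j\varphi(t,s+j\tau).
\end{equation}
Let $t_0=1-\tau_0$, and let $\tau=\tau_0/N$ for a large integer $N$. Consider the random walk $(s_k)$ which starts at $2\tau_0$ and takes the step $j\tau$ with probability $p_j$. Stop it when it leaves $[C_1\tau,1]$, or after $t_0/\tau$ steps if that comes first. Let $s_*\in(0,1+\tau]$ be its final position. Iterating \eqref{eq:super} gives
\[
\varphi(t_0,2\tau_0)\geq-D\,\E s_*.
\]

The variance of the unstopped walk after $t_0/\tau$ steps is at most $\tau$. By Kolmogorov's maximal inequality,
\[
\max_{k\leq t_0/\tau}|s_k-(2\tau_0-c_\eta k\tau)|\to0
\]
in probability as $N\to\infty$. Our choice of $\tau_0$ ensures that $2\tau_0<c_\eta t_0<1$. With probability tending to one, the walk therefore stops by leaving the interval at its lower end. Thus $\E s_*\to0$, and $\varphi(t_0,2\tau_0)\geq0$ as required.
\end{proof}

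\section{Proof of the Khintchine dichotomy}

We now deduce Theorem \ref{thm:khin}. We use Dani's correspondence in the manner of \cite{KM}, and treat short and long gaps between times separately, as in \cite{KL,BHZ1}.

Fix a smooth probability density $\chi$ on $G$, supported where the operator norms of $g$ and $g^{-1}$ are at most $2$. For $\rho>0$ set
\[
\Phi_\rho(z)=\int_G\chi(g)\,\mathbf 1_{\{\sys\leq\rho\}}(gz)\,dg.
\]
Then $\mathbf 1_{\{\sys\leq\rho/2\}}\leq\Phi_\rho\leq\mathbf 1_{\{\sys\leq2\rho\}}$. Derivatives of $\Phi_\rho$ fall on $\chi$, so Proposition \ref{prop:km}(2) gives, for $\rho\leq1$,
\begin{equation}\label{eq:bump}
\|\Phi_\rho\|_{\infty,\ell}\leq C,\qquad \int\Phi_\rho\,dm_X\asymp\rho^{d+1},\qquad \|\Phi_\rho\|_{2,\ell}^2\leq C\rho^{d+1}.
\end{equation}

Define $t_k$ and $\rho_k$ by
\[
e^{t_k}=2^k/\psi(2^k),\qquad \rho_k^{d+1}=2^k\psi(2^k)^d.
\]
Since $\psi$ is non-increasing, $t_{k+1}-t_k\geq\log2$, and $\sum_k\rho_k^{d+1}$ converges if and only if $\sum_q\psi(q)^d$ does. We discard the finitely many $k$ with $t_k<0$. Up to a change of sign of $p$, the vector of $z_{t_k}(x)$ corresponding to $(p,q)\in\Z^d\times\Z$ has length
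\begin{equation}\label{eq:dani}
\rho_k\max\Big\{\frac{|qx-p|}{\psi(2^k)},\frac{|q|}{2^k}\Big\}.
\end{equation}

\subsection{The convergence case}
Suppose that $\sum_k\rho_k^{d+1}<\infty$. By \eqref{eq:dani}, a solution of $|qx-p|<\psi(q)$ with $2^k\leq q<2^{k+1}$ forces $\sys(z_{t_k}(x))\leq2\rho_k$. For large $k$, \eqref{eq:single} and \eqref{eq:bump} bound the measure of this event by
\[
\int\Phi_{4\rho_k}(z_{t_k})\,d\mu\leq C\rho_k^{d+1}+Ce^{-ct_k}.
\]
These bounds are summable, so $\mu(W(\psi))=0$ by the Borel--Cantelli lemma.

\subsection{The divergence case}
Suppose that $\sum_k\rho_k^{d+1}=\infty$. We may assume that $\psi(q)\to0$, since otherwise $W(\psi)=\R^d$ by Dirichlet's theorem. Put
\[
f_k=\Phi_{\min\{\rho_k,1\}/4},\qquad \alpha_k=\int f_k\,dm_X,\qquad F_k(x)=f_k(z_{t_k}(x)).
\]
Then $\sum_k\alpha_k=\infty$.

If $F_k(x)>0$ and $k$ is large, \eqref{eq:dani} gives $p$ and $1\leq q<2^k$ with $|qx-p|<\psi(2^k)\leq\psi(q)$. If this happens for infinitely many $k$, then either infinitely many pairs $(p,q)$ occur or $x$ is rational. In both cases $x\in W(\psi)$. It therefore suffices to prove that $\sum_kF_k=\infty$ almost everywhere.

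By \eqref{eq:single}, we have
\begin{equation}\label{eq:mean}
\int F_k\,d\mu=\alpha_k+O(e^{-c_1t_k}),
\end{equation}
where $c_1$ is the exponent in that estimate. Choose $\theta\in(0,1)$ with $c_1\theta>\ell(1-\theta)$, and let $j\leq k$. If $t_j\leq\theta t_k$, then \eqref{eq:double} and \eqref{eq:mean} give $\operatorname{Cov}_\mu(F_j,F_k)=O(e^{-ct_k})$.

If $t_j>\theta t_k$, then $F_jF_k=f(z_{t_j})$, where
\[
f=f_j\cdot(f_k\circ a_{t_k-t_j}),\qquad \|f\|_{\infty,\ell}\leq Ce^{\ell(1-\theta)t_k}.
\]
Apply \eqref{eq:single} to $f$ at time $t_j$, and then use Proposition \ref{prop:km}(1) and \eqref{eq:bump}. By the choice of $\theta$, this gives
\[
\int F_jF_k\,d\mu=\alpha_j\alpha_k+O\big(e^{-c(t_k-t_j)}\sqrt{\alpha_j\alpha_k}\big)+O(e^{-ct_k}).
\]
In both cases we obtain
\[
|\operatorname{Cov}_\mu(F_j,F_k)|\leq Ce^{-ck}+Ce^{-c(k-j)}(\alpha_j+\alpha_k).
\]

The sum $\sum_{k\leq n}F_k$ thus has mean $\sum_{k\leq n}\alpha_k+O(1)$ and variance $O(1+\sum_{k\leq n}\alpha_k)$. By Chebyshev's inequality it tends to infinity in probability. As it is non-decreasing in $n$, it tends to infinity almost everywhere. This completes the proof of Theorem \ref{thm:khin}.

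\section{Prospects}\label{sec:prospects}

\subsection{Reducible sponges}
If a carpet has at most one rectangle in each column, then its magnifications collapse onto horizontal lines. The directions in Lemma \ref{lem:rec} are then not spread, and our argument does not apply. Such a carpet resembles a curve, and we expect it to behave like a non-degenerate one unless it lies in a line.

\begin{conj}
A Bernoulli measure on a Bedford--McMullen sponge satisfies the Khintchine dichotomy whenever its support is not contained in an affine hyperplane.
\end{conj}

\subsection{Other non-conformal measures}
Apart from the geometry of approximate cubes, the sponge enters the proof only through Lemmas \ref{lem:prod}, \ref{lem:flat} and \ref{lem:cusp}. It would be interesting to find substitutes for these lemmas for Lalley--Gatzouras and Bara\'nski carpets, where the contraction ratios vary, and for self-affine measures whose linear parts do not commute. Our proof also gives no explicit value for the exponent in Theorem \ref{thm:main}.

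\end{document}
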